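\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The obstacle problem in exterior domains]{Classification of solutions to the obstacle problem in exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35B40, 31B20}
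\keywords{Obstacle problem, exterior domains, quadrature domains}

\begin{abstract}
We classify the solutions of the obstacle problem outside a compact set by their behaviour at infinity. In every dimension $n\geq2$, a solution with unbounded coincidence set differs from exactly one global solution by a term that decays at a sharp rate, and the two coincidence sets agree up to a set of finite measure. For $n\geq3$ we then drop the sign condition, which is the setting of unbounded quadrature domains. Exactly one new behaviour appears: the coincidence set may be a half-infinite tube with asymptotically ellipsoidal cross-sections. Its radius at height $t$ tends to a positive constant if $n\geq4$, and is asymptotic to a multiple of $(\log t)^{-1/4}$ if $n=3$. We show that such solutions exist.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The solutions of the obstacle problem
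\begin{equation}\label{obstacle}
\Delta u=\chi_{\{u>0\}},\qquad u\geq0,
\end{equation}
that are defined on the whole of $\R^n$ are known. So are those of the problem without sign condition,
\begin{equation}\label{nosign}
\Delta u=1-\chi_{\cC_u},\qquad \cC_u:=\{u=|\nabla u|=0\},
\end{equation}
provided they grow at most quadratically, which is automatic for \eqref{obstacle}. The solutions of \eqref{obstacle} are exactly the non-negative solutions of \eqref{nosign}. By a \emph{global solution} we mean a solution $U$ of \eqref{nosign} in $\R^n$ with at most quadratic growth. We call it \emph{thick} if its coincidence set $\cC_U$ has non-empty interior.

\begin{theorem}[\cite{Sak81,CKS,EFW}]\label{thm:global}
A global solution that is not thick is a quadratic polynomial. A thick global solution is non-negative and convex, and its coincidence set is $\R^n$, a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
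\end{theorem}

The planar case is due to Sakai \cite{Sak81}, and the reduction of \eqref{nosign} to \eqref{obstacle} to Caffarelli, Karp and Shahgholian \cite[Theorem II]{CKS}. In higher dimensions, bounded coincidence sets were treated in \cite{FS}, and unbounded ones in \cite{ESW} for $n\geq6$ and in \cite{EFW} for $n\geq3$. Salib and Weiss \cite{SW} gave a proof for $n=2$ that uses no complex analysis, and they pointed to exterior domains as a problem for real-variable methods.

An \emph{exterior solution} is a $C^1$ function that solves \eqref{nosign} in the complement of some compact set. Such functions need not be convex, and their free boundaries may be singular. Karp and Shahgholian \cite{KS} showed that if $\cC_u$ is not too thin at infinity, then the inversion of the free boundary is $C^1$ near the origin. As Karp notes in \cite{Karp}, this does not provide an asymptotic plane. Recently Eberle, Salib, Weiss and Shahgholian \cite{ESWS} considered non-negative exterior solutions, for $n\geq3$, whose blow-down is a polynomial with one-dimensional kernel. They proved that the cross-sections of $\cC_u$ through distant regular points are $C^2$-close to ellipsoids, and they left the classification of exterior solutions open.

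Our first result gives this classification. Set $\alpha_2=\frac12$, and $\alpha_n=n-2$ for $n\geq3$.

\begin{theorem}\label{thm:sign}
Let $n\geq2$ and let $u\geq0$ be an exterior solution. If $n=2$, assume that $\cC_u$ is unbounded. Then there is exactly one non-negative global solution $U$ with $u-U\to0$ at infinity. Moreover:
\begin{enumerate}[(i)]
\item $|u-U|\leq C|x|^{-\alpha_n}$ outside a ball;
\item the symmetric difference $\cC_u\triangle\cC_U$ has finite measure;
\item if $U$ is thick then, outside a ball, $\p\cC_u$ is analytic and is the normal graph over $\p\cC_U$ of a function $\psi$ with $|\psi(z)|\leq C|z|^{-\alpha_n}$, all of whose derivatives tend to zero at infinity.
\end{enumerate}
\end{theorem}

The main result of the paper removes the sign condition. The comparison principle is then lost, and a further family of solutions appears.

\begin{definition}[Needle solutions]\label{def:needle}
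Let $n\geq3$. An exterior solution $u$ is a \emph{needle solution} if, after a rigid motion, $\cC_u\cap\{x_n\leq T\}$ is bounded for every $T$, and there is an ellipsoid $E\subset\R^{n-1}$ centred at the origin such that
\[
\rho_n(t)^{-1}\{x':(x',t)\in\cC_u\}\longrightarrow E\qquad\text{smoothly as }t\to+\infty .
\]
Here $\rho_3(t)=(\log t)^{-1/4}$, and $\rho_n(t)=1$ for $n\geq4$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\geq3$ and let $u$ be an exterior solution with $u=o(|x|^3)$, such that the interior of $\cC_u$ is unbounded. Then exactly one of the following holds.
\begin{enumerate}[(a)]
\item All conclusions of Theorem \ref{thm:sign} hold for $u$. If $U$ is thick, then $u\geq0$ outside a ball.
\item $u$ is a needle solution.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exist}
Let $n\geq3$ and let $p$ be a positive definite quadratic form on $\R^{n-1}$ with $\Delta p=1$. There is a needle solution $u=p(x')+O(|x|)$. It can be chosen so that $u>0$ on $\overline{B_1}$ and $\Delta u=1-\chi_{\cC_u}-M\chi_{B_1}$ in all of $\R^n$, for some $M>0$.
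\end{theorem}

The cases excluded above are elementary. If the interior of $\cC_u$ is bounded, then $\Delta u=1$ outside a ball. If also $u\geq0$ or $u=o(|x|^3)$, Liouville's theorem gives a quadratic polynomial $q$ with
\begin{equation}\label{bounded}
u=q+O(|x|^{2-n})\quad(n\geq3),\qquad u=q+a\log|x|+O(|x|^{-1})\quad(n=2).
\end{equation}
The exponent $\alpha_n$ in (i) and the growth condition in Theorem \ref{thm:main} are optimal; see Remarks \ref{rem:rate} and \ref{rem:growth}.

An open set $\Omega$ is a \emph{quadrature domain} for a distribution $\mu$ with compact support in $\Omega$ if $\int_\Omega h=\langle\mu,h\rangle$ for all integrable harmonic functions $h$ on $\Omega$. There is then a function $u=O(|x|^2\log|x|)$ with $\Delta u=\chi_\Omega-\mu$ and $u=|\nabla u|=0$ off $\Omega$ \cite{KM96}. This is an exterior solution, so Theorem \ref{thm:main} and \eqref{bounded} give the following.

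\begin{corollary}\label{cor:QD}
The complement of a quadrature domain in $\R^n$, $n\geq3$, either differs by a set of finite measure from $\emptyset$ or from one of the sets in Theorem \ref{thm:global}, or coincides outside a ball, up to a null set, with the coincidence set of a needle solution.
\end{corollary}

In the plane, unbounded quadrature domains were described with complex analysis by Shapiro \cite{Sha} and Sakai \cite{Sak93}. Karp \cite{Karp} showed that an unbounded boundary of a simply connected one is asymptotic to a line, a parabola or a ray, and he expected a similar structure in higher dimensions. Corollary \ref{cor:QD} supplies that structure, with needles in place of the ray. The geometric part of Theorem \ref{thm:sign} for $n=2$ overlaps with these works, and we do not revisit sign-changing solutions in the plane.

We use Theorem \ref{thm:global} and do not reprove it. When $U$ is a polynomial, our results show that $\cC_u$ has finite measure and lies within distance $C|x|^{-\alpha_n/2}$ of $\{U=0\}$. They do not give the shape of this thin set, on which \cite{ESWS} has complementary information.

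Theorem \ref{thm:sign} is proved by solving \eqref{obstacle} in large balls with boundary values $u$. This replacement is also used in \cite{ESWS}, where it is estimated in energy. We estimate it pointwise, and this lets us pass to the limit. For $n\geq3$ the argument needs only $\liminf_{|x|\to\infty}u\geq0$, so Theorem \ref{thm:main} reduces to deciding when this inequality fails.

For that we differentiate $u$ along the kernel of its blow-down. As in \cite{CKS,EFW}, the Alt--Caffarelli--Friedman (ACF) formula forces such a derivative to have a sign, here only up to a decaying error. If the derivative does not decay, we show that the error is integrable along lines, which bounds $u$ from below. If it decays, then $\chi_{\cC_u}$ has finite total variation along the kernel. A kernel of dimension at least two is connected at infinity, and $u$ has a single limit along it. A one-dimensional kernel has two ends, and needles arise when the ends behave differently. For $n=3$ the derivative just fails to be integrable, and we derive instead a differential equation for the area of the cross-sections.

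\subsection{Structure of the paper}
Section \ref{sec:prelim} collects known facts and the ACF dichotomy. Section \ref{sec:match} constructs the matching global solution and proves Theorem \ref{thm:sign}. Section \ref{sec:blowdown} studies the growth and the blow-downs of sign-changing solutions. Sections \ref{sec:mono} and \ref{sec:decay} treat non-decaying and decaying derivatives. Theorems \ref{thm:main} and \ref{thm:exist} are proved in Section \ref{sec:proof}. A potential estimate is deferred to Appendix \ref{app}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $v_\pm=\max\{\pm v,0\}$ and $\cC=\cC_u$. For a set $S$ we put $S_t=\{x':(x',t)\in S\}$. The fundamental solution $\Gamma$ satisfies $-\Delta\Gamma=\delta_0$. Constants may depend on $u$. We fix a smooth function $0\leq\zeta\leq1$ that vanishes near $\overline{B_2}$ and equals $1$ outside $B_3$.

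After a rescaling $u(Rx)/R^2$ and multiplication by a cut-off function, we may assume that an exterior solution is defined on $\R^n$, vanishes in $B_{1/2}$, and satisfies
\begin{equation}\label{normal}
\Delta u=1-\chi_{\cC}+f,\qquad f\in L^\infty(\R^n),\quad\supp f\subset B_1 .
\end{equation}
This preserves non-negativity, and we assume it throughout.

\subsection{Basic properties of solutions}
The following facts are in \cite[Theorems I and III, Section 4]{CKS} and \cite{PSU}.

\begin{lemma}\label{lem:basic}
Solutions of \eqref{nosign} in an open set have these properties.
\begin{enumerate}[(i)]
\item $\|D^2u\|_{L^\infty(B_{r/2})}\leq C(n)\big(1+r^{-2}\fint_{B_r}|u|\big)$, and $|\p\cC_u|=0$.
\item If solutions $u_j$ converge locally uniformly, then the limit $U$ is a solution, $u_j\to U$ in $C^1_{\rm loc}$, and $\chi_{\cC_{u_j}}\to\chi_{\cC_U}$ in $L^1_{\rm loc}$.
\item Suppose this limit is the restriction of a thick global solution. Then on each compact set, for large $j$, we have $u_j\geq0$ and $\p\cC_{u_j}$ is analytic. The sets $\cC_{u_j}$ converge to $\cC_U$ as smooth domains.
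\end{enumerate}
\end{lemma}

Part (iii) follows from non-degeneracy in the interior of $\cC_U$. Near $\p\cC_U$, where rescalings of $U$ are close to half-space solutions, it follows from \cite[Lemma 4.2]{CKS} and the regularity theory of \cite{Caf,KN}.

\begin{lemma}\label{lem:thick}
Let $U$ be a thick global solution. Then $\cC_U$ is a union of closed balls of a fixed radius $r_0>0$. If $U(x_j)\to0$, then a subsequence of $U(x_j+\cdot)$ converges to a thick global solution.
\end{lemma}

\begin{proof}
The first claim is read off from Theorem \ref{thm:global}. Since $0\leq D^2U\leq I$, the second follows once we know that $\dist(x_j,\cC_U)\to0$. Suppose that this distance is at least $\delta>0$. Let $z_j\in\cC_U$ be nearest to $x_j$, and pass to a subsequence such that $\nu_j=(x_j-z_j)/|x_j-z_j|\to\nu$ and $U(z_j+\cdot)\to\tilde U$. By convexity $U(z_j+\delta\nu_j)\leq U(x_j)$. So the convex function $\tilde U\geq0$ vanishes at $\delta\nu$ and on a ball, hence on an open subset of $\{x\cdot\nu>0\}$. But $\Delta\tilde U=1$ in this half-space, because $\cC_U-z_j\subset\{x\cdot\nu_j\leq0\}$.
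\end{proof}

\subsection{A dichotomy at infinity}
A continuous function $v$ on $\{|x|\geq1\}$ is \emph{admissible} if $v_+$ and $v_-$ are subharmonic in $\{|x|>1\}$. We shall use three examples:
\begin{itemize}
\item $\p_eu$, which is harmonic where it does not vanish;
\item $u-U$, if $u\geq0$ and $U$ is a non-negative global solution;
\item $u-q$, for $u$ of any sign, if $q\geq0$ is a quadratic polynomial with $\Delta q=1$. Indeed, $u-q$ is superharmonic, and it is harmonic where it is positive.
\end{itemize}
For admissible $v$ we have $|\Delta v|\leq\Delta|v|$ as measures. Testing with a cut-off function gives
\begin{equation}\label{mass}
|\Delta v|(B_r(z))\leq Cr^{n-2}\sup_{B_{5r/4}(z)}|v|\qquad\text{if }B_{5r/4}(z)\cap B_1=\emptyset .
\end{equation}

\begin{lemma}\label{lem:dich}
Let $v$ be admissible and let $M=\max_{\p B_1}|v|$.
\begin{enumerate}[(i)]
\item If $v\to0$ at infinity, then $|v|\leq M|x|^{2-n}$.
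\item If $v_+=O(|x|^{2-n})$, then $\Delta v_+$ has finite mass in $\{|x|>2\}$. The same holds for $v_-$.
\item Let $n\geq3$. Suppose that $v$ is Lipschitz, does not tend to zero at infinity, and satisfies $\liminf_{r\to\infty}r^{-1}\max_{\p B_r}|v|=0$. Then one of $v_\pm$ is $O(|x|^{2-n-\eps})$ for some $\eps>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the maximum principle. Part (ii) follows by testing $\Delta v_+$ with cut-off functions of $B_R\setminus B_2$ and letting $R\to\infty$.

For (iii), extend $g^\pm=(v_\pm-M|x|^{2-n})_+$ by zero to $B_1$. These functions are subharmonic in $\R^n$ and $g^+g^-=0$. By \cite{ACF}, the functional
\[
r^{-4}\int_{B_r}\frac{|\nabla g^+|^2}{|x|^{n-2}}\int_{B_r}\frac{|\nabla g^-|^2}{|x|^{n-2}}
\]
is non-decreasing in $r$. It is at most $Cr^{-4}\max_{\p B_{2r}}|v|^4$, so it vanishes identically. Replacing $v$ by $-v$ if necessary, we get $g^+\equiv0$. Then $g^-\not\equiv0$, since $v\not\to0$.

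The function $S(r)=\max_{\p B_r}g^-$ is non-decreasing, and $0<S(r)\leq Cr$ for large $r$. Hence at least $J/2-C$ of the radii $r=2^j$, $2\leq j\leq J$, satisfy $0<S(2r)\leq4S(r)$. For such $r$, let $x_0\in\p B_r$ be a maximum point of $g^-$. The mean value inequality shows that $g^->0$, and hence $v_+=0$, on at least a quarter of $B_{r/2}(x_0)$.

Put $T(r)=r^{n-2}\max_{\p B_r}v_+$. By the maximum principle $v_+\leq T(r)|x|^{2-n}$ for $|x|\geq r$, so $T$ is non-increasing. For a radius $r$ as above, apply the weak Harnack inequality in $B_{2r}\setminus B_{r/4}$ to the non-negative superharmonic function $T(r/4)|x|^{2-n}-v_+$. This gives $T(r)\leq(1-c)T(r/4)$ with $c=c(n)\in(0,1)$. Therefore $T(2^J)\leq C(1-c)^{J/4}$.
\end{proof}

\section{Matching with a global solution}\label{sec:match}

Let $U_R$ be the solution of \eqref{obstacle} in $B_R$ with boundary values $u_+$.

\begin{lemma}\label{lem:comp}
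Let $n\geq3$ and let $u$ be an exterior solution that is bounded from below. Then there is a non-negative global solution $U$ such that $u-U$ is bounded. If
\begin{equation}\label{N}
\liminf_{|x|\to\infty}u(x)\geq0,
\end{equation}
then $u-U\to0$ at infinity.
\end{lemma}

\begin{proof}
Let $P=\Gamma*|f|$. On $\{u-P>U_R\}$ we have $u>0$, so $\Delta(u-P-U_R)\geq0$ there. Hence $u-P\leq U_R$ in $B_R$.

Let $\delta>0$ satisfy $\liminf_{|x|\to\infty}u>-\delta$. Choose $A>0$ such that
\[
W=u+\delta+P+A\,\Gamma*\chi_{B_1}\geq0\quad\text{in }\R^n .
\]
Then $\Delta W\leq1$, and $W\geq u_+$ on $\p B_R$ for large $R$. On $\{U_R>W\}$ we have $\Delta U_R=1$, so $U_R\leq W$.

A subsequence of $U_R$ therefore converges to a non-negative global solution $U$, and $u-P\leq U\leq W$ for every such $\delta$. Both claims follow.
\end{proof}

In the plane there are no decaying potentials, and the coincidence set has to take over their role.

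\begin{lemma}\label{lem:plane}
Let $n=2$ and let $u\geq0$ be an exterior solution with $\cC$ unbounded. Then $|u-U|\leq C|x|^{-1/2}$ for some non-negative global solution $U$.
\end{lemma}

\begin{proof}
\textit{Case 1: $|\cC|=\infty$.} The function $w_R=u-U_R$ vanishes on $\p B_R$, so $\int_{B_R}\sgn(w_R)\Delta w_R\leq0$. Also
\[
\sgn(w_R)\Delta w_R\geq|\chi_{\cC}-\chi_{\{U_R=0\}}|-|f| .
\]
Hence
\begin{equation}\label{L1}
|(\cC\cap B_R)\triangle\{U_R=0\}|\leq\|f\|_{L^1}.
\end{equation}
So $\Delta w_R$ is bounded in $L^1\cap L^\infty$. The Green function of $B_R$ has gradient at most $C/|x-y|$, and thus the $w_R$ are uniformly Lipschitz. Fix $\rho$ with $|\cC\cap B_\rho|>\|f\|_{L^1}$. By \eqref{L1}, $w_R$ has a zero in $B_\rho$ for $R>\rho$. So $w_R$ is uniformly bounded in $B_1$, and then in $B_R$ by the maximum principle.

In the limit we obtain a non-negative global solution $U$ such that $w=u-U$ is bounded and admissible. By Lemma \ref{lem:dich}(ii), $|\cC\triangle\cC_U|<\infty$. The convex set $\cC_U$ therefore has infinite measure and contains a half-strip. In this half-strip $u$ is bounded and $\{u>0\}$ has finite measure. By Lemma \ref{lem:basic}(ii) and (iii), applied to translates of $u$, the function $u$ vanishes far out on the middle line of the half-strip.

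In suitable polar coordinates, $|w|$ is thus bounded and subharmonic in $\{r>r_1,\ 0<\theta<2\pi\}$ and vanishes on the slit. The harmonic measure of the circle $\{r=r_1\}$ in this domain is $O(r^{-1/2})$, and the estimate follows.

\textit{Case 2: $|\cC|<\infty$.} Let
\[
V(x)=\int(\Gamma(x-y)-\Gamma(y))(\chi_\cC-f)(y)\,dy .
\]
The density lies in $L^1\cap L^\infty$, so $\nabla V\to0$ at infinity. The function $q=u-V$ satisfies $\Delta q=1$ and $q\geq-C(1+|x|)$. It is therefore a convex quadratic polynomial. Choose $z_j\in\cC$ with $|z_j|\to\infty$. Then $\nabla q(z_j)\to0$, so after a rigid motion $q=\frac12x_1^2+c$.

Put $U=\frac12x_1^2$ and $w=u-U=o(|x|)$. Outside a disc, $w_-$ is subharmonic and vanishes on $\{x_1=0\}$. The Phragm\'en--Lindel\"of principle in the two half-planes gives $w_-\leq C/|x|$. Outside the disc, $w$ is superharmonic and $w_+$ is subharmonic. The weak Harnack inequality for $w+C/r$ in $B_{2r}\setminus B_{r/2}$ and the mean value inequality for $w_+$ now give
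\begin{equation}\label{harnack}
\max_{\p B_r}w_+\leq C\Big(\min_{\p B_r}w+\frac Cr\Big).
\end{equation}
The minimum is non-positive for $r=|z_j|$. By the maximum principle between these circles, $w\to0$. The mean of $w$ over $\p B_r$ is concave in $\log r$ and tends to zero, so it is non-positive for all large $r$. Then \eqref{harnack} gives $w_+\leq C/|x|$.
\end{proof}

\begin{proposition}\label{prop:fine}
Let $u$ be an exterior solution, with $u\geq0$ and $\cC$ unbounded if $n=2$. Suppose that \eqref{N} holds. Then all conclusions of Theorem \ref{thm:sign} hold. If $U$ is thick, then $u\geq0$ outside a ball.
\end{proposition}

\begin{proof}
The two lemmas give a non-negative global solution $U$ with $u-U\to0$. It is unique, because the modulus of the difference of two non-negative global solutions is subharmonic.

\textit{Step 1: Sign and decay.} Let $U$ be thick, and suppose that $u(x_j)<0$ with $|x_j|\to\infty$. Then $U(x_j)\to0$. By Lemma \ref{lem:thick}, a subsequence of $u(x_j+\cdot)$ converges to a thick global solution, which contradicts Lemma \ref{lem:basic}(iii). So $u\geq0$ outside a ball.

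Whether $U$ is thick or a polynomial, $u-U$ is therefore admissible after a rescaling. Lemma \ref{lem:dich}(i) and Lemma \ref{lem:plane} give (i). Since $|\Delta(u-U)|=\chi_{\cC\triangle\cC_U}$ outside a ball, Lemma \ref{lem:dich}(ii) gives (ii).

\textit{Step 2: The graph.} Let $U$ be thick, and let $x_j\to\infty$ lie on $\p\cC$ or on $\p\cC_U$. Then $U(x_j)\to0$, so along a subsequence $u(x_j+\cdot)$ and $U(x_j+\cdot)$ have the same thick limit. By Lemma \ref{lem:basic}(iii), both free boundaries converge smoothly to the free boundary of this limit. This proves (iii), except for the rate.

\textit{Step 3: The rate.} We use a barrier argument of Caffarelli, as in \cite[Lemma 4.2]{CKS}. Let $v_1,v_2$ solve \eqref{obstacle} in $B_{r}(z)$ and let $\delta>0$. We claim that
\begin{equation}\label{barrier}
v_1-(1+\delta)v_2\geq-\frac{\delta r^2}{8n}\ \text{ in }B_r(z)\quad\Longrightarrow\quad v_1\geq v_2\ \text{ in }B_{r/2}(z).
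\end{equation}
Indeed, let $x_0\in B_{r/2}(z)$ with $v_2(x_0)>0$. The function $v_1-(1+\delta)v_2+\frac{\delta}{2n}|x-x_0|^2$ is superharmonic in $\{v_2>0\}\cap B_{r/2}(x_0)$ and non-negative on the boundary of this set. Evaluating it at $x_0$ proves the claim.

Let $z\in\p\cC_U$ be distant, with outer normal $e$, and let $r_0$ be as in Lemma \ref{lem:thick}. For $x\in B_{r_0}(z)$ we have $U(x-r_0e)=0$. By convexity, for $0<\delta<1$,
\[
U(x+\delta r_0e)\geq(1+\delta)U(x),\qquad U(x)\geq(1+\delta)U(x-\delta r_0e).
\]
By (i), $|u-U|\leq\eps:=C|z|^{-\alpha_n}$ in $B_{r_0}(z)$. Take $\delta=16n\eps/r_0^2$. Two applications of \eqref{barrier} give
\[
U(\cdot-\delta r_0e)\leq u\leq U(\cdot+\delta r_0e)\quad\text{in }B_{r_0/2}(z).
\]
Hence $|\psi(z)|\leq\delta r_0$.
\end{proof}

Theorem \ref{thm:sign} is the case $u\geq0$ of Proposition \ref{prop:fine}.

\begin{remark}\label{rem:rate}
For $n\geq3$, the exterior solution $|x|^2/2n+|x|^{2-n}$ shows that $\alpha_n$ is optimal in (i). For $n=2$, let $\cC_U$ be a parabolic region and let $K$ be a closed disc disjoint from it. Solve \eqref{obstacle} in $B_R\setminus K$ with data $U+1$ on $\p K$ and $U$ on $\p B_R$, and let $R\to\infty$. The limit satisfies $U\leq u\leq U+1$, so $U$ is its matching solution. The difference $u-U$ is positive and harmonic outside $\cC_U\cup K$. It therefore dominates a multiple of the Green function of $\R^2\setminus\cC_U$, which decays like $|x|^{-1/2}$ along the axis.
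\end{remark}

\section{Blow-down analysis}\label{sec:blowdown}

In Sections \ref{sec:blowdown}--\ref{sec:decay}, $u$ satisfies the hypotheses of Theorem \ref{thm:main}. We first show that $u$ grows quadratically, by running an argument of Andersson, Lindgren and Shahgholian \cite{ALS} at large scales. For null quadrature domains the conclusion is in \cite{KM12}.

\begin{proposition}\label{prop:growth}
$D^2u\in L^\infty(\R^n)$.
\end{proposition}

\begin{proof}
In $B_R$, write $u$ as $-\Gamma*(\chi_{B_R}\Delta u)$ plus a harmonic function. The Hessian of the first term is bounded in BMO, uniformly in $R$. The third derivatives of the second are $o(1)$ on $B_{R/2}$, because $u=o(|x|^3)$. Letting $R\to\infty$ shows that $D^2u\in\mathrm{BMO}(\R^n)$.

Put $A_r=\fint_{B_r}D^2u$ and $\theta_r=(|\cC\cap B_r|/|B_r|)^{1/2}$. For $r\geq2$ write $u=g+h$, where $g=\Gamma*(\chi_{B_r}(1-\Delta u))$. Since $B_{1/2}\subset\cC$, \eqref{normal} gives $\fint_{B_r}|D^2g|^2\leq C\theta_r^2$. The matrix $D^2h$ is harmonic in $B_r$. By the mean value property and the BMO bound,
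\[
|A_r-A_{r/2}|\leq C\theta_r,\qquad \sup_{B_{r/2}}|D^2h-A_r|\leq C .
\]
As $D^2h=-D^2g$ almost everywhere on $\cC$, we obtain $(|A_r|-C)\theta_{r/2}\leq C\theta_r$. So there is $K\geq|A_1|$ such that $|A_r|>K$ implies $\theta_{r/2}\leq\theta_r/2$.

Suppose that $|A_{2^j}|>K$, and let $i<j$ be the largest index with $|A_{2^i}|\leq K$. Then $\theta_{2^l}\leq2^{l-j}$ for $i<l\leq j$, so $|A_{2^j}|\leq K+2C$. Hence $\fint_{B_r}|D^2u|\leq C$ for all $r\geq1$. Poincar\'e's inequality on dyadic balls gives $\fint_{B_r}|u|\leq Cr^2$, and Lemma \ref{lem:basic}(i) completes the proof.
\end{proof}

\begin{remark}\label{rem:growth}
The hypothesis $u=o(|x|^3)$ cannot be relaxed to $u=O(|x|^3)$. The image of $\{|w|>1\}$ under $z=w+\frac14w^{-2}$ has the Schwarz function $S=w^{-1}+\frac14w^2$. The function defined there by $4\p_zu=\bar z-S$, with zero boundary values and extended by zero, solves \eqref{nosign} in $\R^2$ and has cubic growth. Adding variables gives a solution whose coincidence set is a cylinder over a bounded region that is not an ellipse.
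\end{remark}

A \emph{blow-down} is a $C^1_{\rm loc}$ limit of $u(r_jx)/r_j^2$ with $r_j\to\infty$. Every blow-down is a global solution.

\begin{proposition}\label{prop:blowdown}
Either $u\geq0$ outside a ball, or every blow-down is a homogeneous quadratic polynomial $p$ with $\Delta p=1$.
\end{proposition}

\begin{proof}
Let $Z=x\cdot\nabla u-2u$. The Weiss energy \cite{Wei}
\[
W(r)=r^{-n-2}\int_{B_r}(|\nabla u|^2+2u)-2r^{-n-3}\int_{\p B_r}u^2
\]
is bounded, and
\[
W'(r)=2r^{-n-4}\int_{\p B_r}Z^2+2r^{-n-3}\int_{B_r}Z(1-\Delta u).
\]
The last integrand vanishes outside $B_1$, since $Z=0$ on $\cC$. Hence $\int_{|x|>1}Z^2|x|^{-n-4}<\infty$, and all blow-downs are $2$-homogeneous.

By Theorem \ref{thm:global}, each blow-down is zero, a half-space solution $\frac12(x\cdot e)_+^2$, or a polynomial with Laplacian $1$. These are disjoint closed classes, and the set of blow-downs is connected. So either all blow-downs are polynomials with Laplacian $1$, or all are thick. In the second case, points $x_j\to\infty$ with $u(x_j)<0$ would contradict Lemma \ref{lem:basic}(iii) at the scales $r_j=|x_j|$.
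\end{proof}

The next lemma rules out sign-changing blow-downs. Its proof shows that a negative eigenvalue of the averaged Hessian persists at all smaller scales.

\begin{lemma}\label{lem:semidef}
Let $u_j$ solve \eqref{nosign} in $B_2$, with uniformly bounded Hessians and with $0$ in the interior of $\cC_{u_j}$. If $u_j$ converges to a quadratic polynomial $q$ with $\Delta q=1$, then $D^2q\geq0$.
\end{lemma}

\begin{proof}
For a solution $v$, consider the matrix of trace one
\[
Q_v(r)=\fint_{B_r}\Big(D^2v+\frac1n\chi_{\cC_v}I\Big).
\]
Let $\Phi$ be the radial function supported in $\overline{B_{2r}}$ with $\Delta\Phi=|B_{2r}|^{-1}\chi_{B_{2r}}-|B_r|^{-1}\chi_{B_r}$. Then
\[
\int D^2v\,\Delta\Phi=\int\Delta v\,D^2\Phi=-\int_{\cC_v}D^2\Phi .
\]
Taking trace-free parts gives
\begin{equation}\label{drift}
Q_v(2r)-Q_v(r)=\frac1{|B_1|}\int_{\cC_v\cap(B_{2r}\setminus B_r)}\Big(\frac In-\frac{y\otimes y}{|y|^2}\Big)\frac{dy}{|y|^n}.
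\end{equation}

Suppose that the least eigenvalue of $D^2q$ is $-2\gamma<0$. Let $b_j(r)$ be the least eigenvalue of $Q_{u_j}(r)$. This is a continuous function of $r$, equal to $1/n$ for small $r$, and $b_j\to-2\gamma$ locally uniformly in $(0,1]$. So there are $r_j\to0$ with
\[
b_j(r_j)=-\gamma,\qquad b_j<-\gamma\ \text{ on }(r_j,1].
\]
A subsequence of $v_j=u_j(r_j\cdot)/r_j^2$ converges to a global solution $v$, and the least eigenvalue of $Q_v(1)$ is $-\gamma$. So $v$ is not convex. By Theorem \ref{thm:global} it is a quadratic polynomial, and it is homogeneous since $v(0)=|\nabla v(0)|=0$.

Let $e_j$ be a unit eigenvector of $Q_{v_j}(2)$ for the eigenvalue $b_j(2r_j)$. We may assume that $e_j\to e$. Since $Q_v(2)=Q_v(1)=D^2v$, we have $\p_ev(y)=-\gamma\,y\cdot e$. As $\nabla v_j=0$ on $\cC_{v_j}$, it follows that $y\cdot e_j\to0$ uniformly on $\cC_{v_j}\cap B_2$. For large $j$, \eqref{drift} then gives
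\[
-\gamma=b_j(r_j)\leq e_j\cdot Q_{v_j}(1)e_j\leq e_j\cdot Q_{v_j}(2)e_j=b_j(2r_j)<-\gamma ,
\]
a contradiction.
\end{proof}

\begin{corollary}\label{cor:p}
If all blow-downs are polynomials with Laplacian $1$, then one of them is non-negative and has a singular Hessian.
\end{corollary}

\begin{proof}
Take interior points $z_j$ of $\cC$ with $r_j=|z_j|\to\infty$ and $z_j/r_j\to\omega$, such that $u(r_j\cdot)/r_j^2$ converges to some $p$. Then $\nabla p(\omega)=0$. Now apply Lemma \ref{lem:semidef} to $16r_j^{-2}u(z_j+r_jx/4)$.
\end{proof}

\section{Directions of almost monotonicity}\label{sec:mono}

\begin{proposition}\label{prop:mono}
Suppose that $\p_ep\equiv0$ for some blow-down $p$ and some unit vector $e$, and that $\p_eu$ does not tend to zero at infinity. Then \eqref{N} holds.
\end{proposition}

\begin{proof}
Let $p$ be the blow-down along $r_j$. We may assume that $e=e_n$. The function $v=\p_nu$ is admissible and Lipschitz, and $\sup_{B_{r_j}}|v|=o(r_j)$. By Lemma \ref{lem:dich}(iii) we have, after a reflection, $v_+\leq C(1+|x|)^{2-n-\eps}$. Since $n\geq3$, this bound is integrable along lines. For $t\geq x_n$ we get
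\begin{equation}\label{almost}
u(x)\geq u(x',t)-\eta(x),\qquad\eta(x):=\int_{x_n}^\infty v_+(x',s)\,ds .
\end{equation}
The function $\eta$ is bounded, and it tends to zero as $|x'|+(x_n)_+\to\infty$.

\textit{Step 1: There is $\rho>0$ with $\limsup_{t\to+\infty}|\cC\cap B_\rho(te_n)|>0$.}
Suppose not. Put $\mu_\pm=\Delta v_\pm$, so that $\mu_+-\mu_-=-\p_n\chi_\cC$ in $\{|x|>1\}$. By Lemma \ref{lem:dich}(ii), $\mu_+$ has finite mass in $\{|x|>2\}$.

Test with $\phi=\zeta(x)a(x')b(x_n)$. Here $0\leq a\leq1$ has compact support, and $b$ rises from $0$ to $1$ on $[-T-1,-T]$, equals $1$ on $[-T,T]$, and falls to $0$ on $[T,T+1]$. Then
\[
\int\phi\,d\mu_-=\int\phi\,d\mu_+-\int_\cC\p_n\phi\leq C+C\,|\cC\cap(\supp a\times[T,T+1])|,
\]
with $C$ independent of $a$ and $T$. Letting $T\to\infty$ and then $a\uparrow1$ shows that $\int\zeta\,d\mu_-<\infty$.

Thus $\nu=-\Delta(\zeta v)$ is a finite signed measure. The function $\zeta v-\Gamma*\nu$ is harmonic in $\R^n$, and the mean of its modulus over $B_{r_j}$ is $o(r_j)$. So it is a constant $c$. For each fixed $\delta>0$, the mean of $\Gamma*\nu$ over $B_\delta(x)$ tends to zero as $x\to\infty$. Since $v$ is Lipschitz, $v\to c$ at infinity. But $v$ vanishes on the unbounded set $\cC$, so $c=0$, contrary to our hypothesis.

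\textit{Step 2: Conclusion.}
By Step 1, Proposition \ref{prop:growth} and Lemma \ref{lem:basic}(ii), there are $t_j\to+\infty$ such that $u(\cdot+t_je_n)$ converges to a thick global solution. This limit is non-negative, so \eqref{almost} gives $u\geq-\eta$. To obtain \eqref{N} it remains to treat the region where $x'$ is bounded and $x_n\to-\infty$.

By Lemma \ref{lem:comp} there is a non-negative global solution $U$ with $u-U$ bounded. It is convex. By \eqref{almost} it is bounded above on each upward vertical ray, so $\p_nU\leq0$.

Suppose that $U$ is bounded on some vertical line. By convexity it is then independent of $x_n$, so the oscillation of $u$ on vertical lines is uniformly bounded. As $\eta$ is bounded, $\int_\R|v(x',s)|\,ds\leq C$ for all $x'$. The mean value inequality for $|v|$ on $B_{|x|/2}(x)$ gives $|v(x)|\leq C/|x|$, contrary to our hypothesis.

Hence $U(x',t)\to+\infty$ as $t\to-\infty$. The convergence is monotone, and so locally uniform in $x'$. The same then holds for $u$.
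\end{proof}

\section{Directions of decay}\label{sec:decay}

Define the linear space
\[
D=\{e\in\R^n:\p_eu\to0\text{ at infinity}\}.
\]
In this section we assume that every blow-down is a polynomial with Laplacian $1$ whose Hessian has kernel exactly $D$. We fix the blow-down $p\geq0$ of Corollary \ref{cor:p}. Then $k=\dim D\geq1$. We write $x=(x',y)\in D^\perp\times D$, so that $p=p(x')$ is positive definite on $D^\perp$. By Lemma \ref{lem:dich}, for $e\in D$,
\begin{equation}\label{decay}
|\p_eu|\leq C(1+|x|)^{2-n},\qquad\p_e\chi_\cC\ \text{ is a finite measure in }\{|x|>2\}.
\end{equation}

\begin{remark}\label{rem:enough}
If $u-U\to0$ for some global solution $U$, then \eqref{N} holds. This is clear if $U$ is thick. If $U$ is a polynomial, then $D^2U=D^2p\geq0$. By Proposition \ref{prop:growth} and interpolation, $\nabla(u-U)\to0$. So $U$ and $\nabla U$ tend to zero along the unbounded set $\cC$, which forces $\min U=0$.
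\end{remark}

\subsection{Kernels of dimension at least two}

\begin{proposition}\label{prop:k2}
If $k\geq2$, then \eqref{N} holds.
\end{proposition}

\begin{proof}
Let $F=\zeta\chi_\cC$. By \eqref{decay}, the total variation $\tau(x')$ of $F(x',\cdot)$ on $\R^k$ is an integrable function of $x'$. Since $k\geq2$, the Sobolev inequality gives, for almost every $x'$, a constant $F_\infty(x')\in[0,1]$ such that $G(x',\cdot)=F(x',\cdot)-F_\infty(x')$ lies in $L^{k/(k-1)}(\R^k)$. By cutting off, $G(x',\cdot)$ is a limit in total variation of bounded functions with compact support. Hardy's inequality gives
\[
\int_{\R^k}\frac{|G(x',y)|}{|(x',y)-\xi|}\,dy\leq\frac{\tau(x')}{k-1}\qquad\text{for all }\xi\in\R^n .
\]
By the approximation just mentioned, the left-hand side tends to zero as $\xi\to\infty$. By dominated convergence, so does $I(\xi)=\int_{\R^n}|G(x)||x-\xi|^{-1}dx$. Since $|G|\leq1$, we have $\Gamma*|G|\leq C\delta^2+C\delta^{3-n}I$ for every $\delta>0$. Hence $\Gamma*|G|\to0$ at infinity.

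Write $1-\Delta u=F_\infty+G+g$, where $g$ is bounded with compact support, and set $U=u-\Gamma*(G+g)$. Then $u-U\to0$ and $\Delta U=1-F_\infty(x')$. For $e\in D$ the function $U(\cdot+e)-U$ is harmonic and tends to zero, so it vanishes. Thus, for $e\in D\setminus\{0\}$, $U$ is the limit of $u(\cdot+te)$ as $t\to\infty$. So $U$ is a global solution, and Remark \ref{rem:enough} applies.
\end{proof}

\subsection{One-dimensional kernels for \texorpdfstring{$n\geq4$}{n at least 4}}
From now on $D=\R e_n$.

\begin{proposition}\label{prop:n4}
If $k=1$ and $n\geq4$, then \eqref{N} holds or $u$ is a needle solution.
\end{proposition}

\begin{proof}
By \eqref{decay}, the limits $U^\pm(x')=\lim_{t\to\pm\infty}u(x',t)$ exist, and
\begin{equation}\label{ends}
|u(x)-U^\pm(x')|\leq C(1+|x|)^{3-n}\qquad\text{for }\pm x_n\geq0 .
\end{equation}
So $U^\pm$ are global solutions in $\R^{n-1}$ with blow-down $p$, and $U^+-U^-\to0$ as $|x'|\to\infty$. If both are polynomials, they coincide. If both are thick, they coincide because $|U^+-U^-|$ is subharmonic. In either case Remark \ref{rem:enough} gives \eqref{N}.

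Otherwise, after a reflection, $U^+$ is thick and $U^-$ is a polynomial with Hessian $D^2p$. Then the coincidence set of $U^+$ is bounded, so it is an ellipsoid $E$, which we centre at the origin. By \eqref{ends}, $\cC$ lies in a cylinder $\{|x'|\leq C\}$, and Lemma \ref{lem:basic}(iii) shows that $\cC_t\to E$ smoothly as $t\to+\infty$.

The function $U^+-U^-$ is superharmonic, is not harmonic, and tends to zero. So it is positive, and $\min U^-<0$. Hence $|U^-|+|\nabla U^-|\geq c>0$. Since $u(\cdot+te_n)\to U^-$ in $C^1_{\rm loc}$ as $t\to-\infty$, the set $\cC_t$ is empty for very negative $t$.
\end{proof}

\subsection{One-dimensional kernels for \texorpdfstring{$n=3$}{n=3}}
For $S\subset\R^3$ we use a generalised Newtonian potential in the spirit of \cite{KM96,EFW}:
\[
V_S(x)=\int_S\big(\Gamma(x-\xi)-\Gamma(\xi)\big)\,d\xi,\qquad m_S(r)=\int_{S\cap\{|\xi_3|<r\}}\Gamma(\xi)\,d\xi .
\]

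\begin{lemma}\label{lem:tube}
Let $K\geq2$, and let $\lambda:\R\to[0,K]$ satisfy $\lambda(t)=|S_t|$ for almost every $t$.
\begin{enumerate}[(i)]
\item $V_S$ is a $C^1$ function with $\Delta V_S=-\chi_S$ and $\fint_{B_r}|\nabla V_S|\leq C/r$, and
\[
|\nabla V_S(x',t)|\leq C\int_\R\log\Big(1+\frac{\lambda(t+s)}{s^2}\Big)\,ds\leq C\sqrt{\sup\lambda}\,.
\]
\item Suppose also that $S\subset\{|x'|\leq K\}$, and that
\begin{equation}\label{slow}
|\lambda(s)-\lambda(t)|\leq K\,\frac{1+|s-t|}{|t|}\qquad\text{for }|t|\geq K,\ |s-t|\leq\frac{|t|}2 .
\end{equation}
Then, uniformly for $|x'|\leq K$, as $|t|\to\infty$,
\[
V_S(x',t)=\frac{\lambda(t)}{2\pi}\log|t|-m_S(|t|)+O(1).
\]
If $\lambda\to0$ at both $\pm\infty$, the error is $o(1)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}.

\begin{proposition}\label{prop:n3}
If $k=1$ and $n=3$, then \eqref{N} holds or $u$ is a needle solution.
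\end{proposition}

\begin{proof}
\textit{Step 1: Expansion of $u$.}
If $z_j\in\cC$ and $|z_j|\to\infty$, then every limit of $z_j/|z_j|$ is a critical point of a blow-down, and so lies in $D$. Hence $\cC\subset\{|x'|\leq C(1+|x_3|)\}$.

Put $S=\cC\cap\{|x_3|>2\}$. By \eqref{decay}, $t\mapsto|S_t|$ agrees almost everywhere with a right-continuous function $\lambda$ of bounded variation. In particular $\lambda$ is bounded and has limits at $\pm\infty$. Since $\cC$ is closed, $\lambda(t)>0$ implies $\cC_t\neq\emptyset$.

By Liouville's theorem, $u=q+V_S+\Gamma*g$, where $q$ is a quadratic polynomial and $g$ is bounded with compact support. Lemma \ref{lem:tube}(i) and \eqref{decay} give $D^2q=D^2p$ and $\p_3q=0$. After a translation in $x'$,
\begin{equation}\label{rep}
u=p(x')+c_0+V_S+\Gamma*g .
\end{equation}
As $\nabla u=0$ on $\cC$ and $\nabla V_S$ is bounded, $\cC$ lies in a cylinder $\{|x'|\leq K\}$. Now apply \eqref{mass} to $\p_3u$ on the ball with centre $te_3$ and radius $K+1+|s-t|$. Since $\Delta\p_3u=-\p_3\chi_\cC$ there, \eqref{decay} gives \eqref{slow}, after enlarging $K$.

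Put $m=m_S-c_0$, which is non-decreasing. By Lemma \ref{lem:tube}(ii), for $|x'|\leq K$,
\begin{equation}\label{expansion}
u(x',t)=p(x')+\frac{\lambda(t)}{2\pi}\log|t|-m(|t|)+O(1).
\end{equation}
If $m(\infty)\leq0$, then $c_0+V_S\geq-m(\infty)\geq0$, and \eqref{rep} gives \eqref{N}. So assume that $0<m(\infty)\leq\infty$.

\textit{Step 2: Each end is empty or carries a tube.}
We claim that there are $c,T>0$ such that
\begin{equation}\label{lower}
|t|\geq T,\ \ \cC_t\neq\emptyset\quad\Longrightarrow\quad\lambda(t)\geq\frac{c}{\log|t|}.
\end{equation}
If $m(\infty)=\infty$, this follows by evaluating \eqref{expansion} at a point of $\cC$. If $m(\infty)<\infty$, then the limits of $\lambda$ at $\pm\infty$ vanish, so the error in \eqref{expansion} is $o(1)$. Moreover $\nabla V_S(x',t)\to0$ as $|t|\to\infty$ by Lemma \ref{lem:tube}(i), so the points of $\cC_t$ tend to the origin. Evaluating \eqref{expansion} at these points again gives \eqref{lower}.

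Enlarge $T$. By \eqref{slow} and \eqref{lower}, if $|t|\geq T$ and $\cC_t\neq\emptyset$, then $\lambda(s)>0$, and so $\cC_s\neq\emptyset$, whenever $|s-t|\leq1$. Hence $\{|t|\geq T:\cC_t\neq\emptyset\}$ consists of $N$ half-lines, where $N\in\{1,2\}$ because $\cC$ is unbounded. We call these half-lines active.

\textit{Step 3: The area of the cross-sections.}
By \eqref{lower}, $m(\infty)=\infty$. By \eqref{expansion}, on the active half-lines
\[
\lambda(t)\log|t|=2\pi m(|t|)+O(1).
\]
With $\tau=\log r$ we therefore have, almost everywhere,
\[
\frac{dm}{d\tau}=\frac{\lambda(r)+\lambda(-r)}{4\pi}+O(r^{-2})=\frac{N}{2\tau}\big(m+O(1)\big).
\]
So the derivative of $\tau^{-N/2}m$ is $O(\tau^{-1-N/2})$, and $m=a\tau^{N/2}+O(1)$ for some $a$. Since $m\to\infty$, we have $a>0$. On the active half-lines it follows that
\begin{equation}\label{area}
\lambda(t)=(2\pi a+o(1))\rho(t)^2,\qquad\rho(t):=(\log|t|)^{(N-2)/4}.
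\end{equation}

\textit{Step 4: The shape of the cross-sections.}
Let $t$ be active and $|t|$ large. Splitting the integral in Lemma \ref{lem:tube}(i) at $|s|=|t|/2$ gives $|\nabla V_S(\cdot,t)|\leq C\rho(t)$. By \eqref{rep} there is $K_1$ with
\begin{equation}\label{radial}
x'\cdot\nabla_{x'}u(x',t)>0\qquad\text{for }|x'|\geq K_1\rho(t).
\end{equation}
In particular $\cC_t\subset\{|x'|<K_1\rho(t)\}$. Using this for all heights within $|t|/2$ of $t$, we obtain
\[
|\nabla V_S(x',t)|\leq C\frac{\rho(t)^2}{|x'|}+\frac C{|t|}\qquad\text{for }|x'|\geq4K_1\rho(t).
\]

Let $U$ be any limit of $\rho(t)^{-2}u(te_3+\rho(t)x)$ as $|t|\to\infty$. Such limits exist by Proposition \ref{prop:growth}, since $\cC_t\neq\emptyset$. Then $U$ is a global solution, and it is independent of $x_3$ by \eqref{decay}. It satisfies $\nabla(U-p)\to0$ as $|x'|\to\infty$. Its coincidence set has a bounded cross-section $E$, of area $2\pi a$ by \eqref{area} and Lemma \ref{lem:basic}(ii). So $U$ is thick and $E$ is an ellipse.

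These properties determine $U$. Indeed, they imply that $U-p$ is the logarithmic potential of $E$ plus a constant. Two functions with these properties thus have a bounded difference, whose modulus is subharmonic in $\R^2$. The difference is then constant, and it is zero since both functions have minimum zero. In particular $U(-x')=U(x')$, so $E$ is centred at the origin.

By Lemma \ref{lem:basic}(iii), $\rho(t)^{-1}\cC_t\to E$ smoothly, and $u(x',t)\geq0$ for $|x'|\leq K_1\rho(t)$. By \eqref{radial}, $u(\cdot,t)\geq0$ everywhere. If $N=1$, then $u$ is a needle solution. If $N=2$, then $u\geq0$ for large $|x_3|$. For bounded $x_3$ and large $|x'|$ we have $u>0$ by \eqref{rep}, so \eqref{N} holds.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:exist}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:fine}, condition \eqref{N} implies (a). So it suffices to show that \eqref{N} holds or $u$ is a needle solution.

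By Proposition \ref{prop:blowdown} we may assume that all blow-downs are polynomials with Laplacian $1$. The kernel of the Hessian of each of them contains $D$. If one of these kernels is larger than $D$, then Proposition \ref{prop:mono} gives \eqref{N}. Otherwise we are in the setting of Section \ref{sec:decay}, and Propositions \ref{prop:k2}, \ref{prop:n4} and \ref{prop:n3} cover all cases.

The coincidence set of a needle solution has infinite measure and lies in a half-infinite cylinder with bounded base. No coincidence set of a global solution differs from such a set by finite measure. So (a) and (b) exclude each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We impose the constraint $u\geq0$ only in the half-space $H=\{x_n>0\}$.

\textit{Step 1: Barriers.}
We construct $C^1$ functions $\underline u\leq\overline u$, both of the form $p(x')+O(1+|x|)$, with these properties:
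\begin{enumerate}[(1)]
\item $\Delta\overline u\leq1$ in $\R^n$, and $\overline u\geq0$ in $H$;
\item $\Delta\underline u=1$ outside a closed subset of $H\cap\{\underline u<0\}$;
\item $\overline u(te_n)$ is bounded for $t\geq0$, and $\limsup_{t\to-\infty}\overline u(te_n)<0$.
\end{enumerate}

For $n\geq4$, let $S=\{|x'|\leq1,\ x_n\geq0\}$ and $V=\Gamma*\chi_S$. This function is bounded, has a positive lower bound on $S$, and tends to zero along the negative axis. Take $\underline u=p-c$ and $\overline u=p-c+V$, with $c>0$ small.

For $n=3$, let
\[
S=\{x_3\geq2,\ |x'|^2\leq2(\log x_3)^{-1/2}\}.
\]
Then $\lambda(t)=2\pi(\log t)^{-1/2}$ for $t\geq2$, condition \eqref{slow} holds, and $m_S(r)=\sqrt{\log r}+O(1)$. By Lemma \ref{lem:tube}, $V_S$ is Lipschitz, is bounded on the positive axis, and tends to $-\infty$ along the negative axis. So $p+V_S$ is bounded on $S$ and bounded from below on $H$. Take $\underline u=p+V_S-b$ and $\overline u=p+V_S+b$, with $b$ large.

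\textit{Step 2: The solution.}
Let $W=\overline u+M\,\Gamma*\chi_{B_1}$, with $M>0$ to be chosen. Let $u_R$ minimise
\[
\int_{B_R}\tfrac12|\nabla v|^2+(1-M\chi_{B_1})v
\]
among the functions $v\in W+H^1_0(B_R)$ with $v\geq0$ in $H\cap B_R$. Then $u_R$ is the least function in this class with $\Delta u_R\leq1-M\chi_{B_1}$. By (1), $u_R\leq W$. By (2), $\underline u-u_R$ is subharmonic where it is positive, so $u_R\geq\underline u$.

Fix $\rho\geq2$ such that $\underline u>0$ on $\{x_n=0,\ |x'|\geq\rho\}$. For $R>2\rho$, the minimum principle in $B_{2\rho}$ gives $u_R\geq cM-C$ on $B_{3\rho/2}$, with $c,C>0$ independent of $M$ and $R$. Choose $M$ so that $cM-C\geq1$. The constraint is then inactive near $\{x_n\leq0\}\cup\overline{B_\rho}$, and $u_R$ solves \eqref{obstacle} in $(H\cap B_R)\setminus\overline{B_1}$. Hence
\[
\Delta u_R=1-\chi_{\cC_{u_R}}-M\chi_{B_1}\quad\text{in }B_R .
\]
A subsequence converges to a solution $u$ of the same equation in $\R^n$. It satisfies $\underline u\leq u\leq W$, $u\geq0$ in $H$, and $u\geq1$ on $\overline{B_1}$.

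\textit{Step 3: $u$ is a needle solution.}
Otherwise, by Theorem \ref{thm:main} and \eqref{bounded}, $u-U\to0$, where $U$ is non-negative or is a polynomial with Hessian $D^2p$. By (3), $\limsup_{t\to-\infty}u(te_n)<0$, which rules out the first option. In the second, $U$ is affine along the $x_n$-axis. Since $0\leq u(te_n)\leq C$ for $t>0$, it is a non-negative constant there. This is again a contradiction.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:tube}}\label{app}

\begin{proof}[Proof of (i)]
By rearrangement, for almost every $s$,
\[
\int_{S_{t+s}}\frac{d\xi'}{|x'-\xi'|^2+s^2}\leq\pi\log\Big(1+\frac{\lambda(t+s)}{\pi s^2}\Big).
\]
Integrating in $s$ bounds $\int_S|x-\xi|^{-2}d\xi$. This shows that the integral defining $V_S$ converges and may be differentiated, and it gives the pointwise estimate. Finally, $\fint_{B_r}|x-\xi|^{-2}dx\leq C(r+|\xi_3|)^{-2}$, and integration over $S$ gives the averaged estimate.
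\end{proof}

\begin{proof}[Proof of (ii)]
Let $\kappa(s)=(1+s^2)^{-1/2}$ and $x=(x',t)$. We have
\[
4\pi\big(V_S(x)+m_S(|t|)\big)=\int_S\Big(\frac1{|x-\xi|}-\frac{\chi_{\{|\xi_3|\geq|t|\}}}{|\xi|}\Big)d\xi .
\]
Since $|x'|,|\xi'|\leq K$, replacing $|x-\xi|^{-1}$ by $\kappa(t-\xi_3)$ and $|\xi|^{-1}$ by $\kappa(\xi_3)$ changes the right-hand side by at most
\[
E_1=C\int_\R\sqrt{\lambda(t+s)}\,\kappa(s)^3\,ds+Ct^{-2}.
\]
For $|t-\xi_3|\leq1$ we used here that $\int_{A}|x'-\xi'|^{-1}d\xi'\leq C\sqrt{|A|}$ for $A\subset\R^2$. The resulting integral is
\[
\int_\R\lambda(s)\big(\kappa(t-s)-\kappa(s)\chi_{\{|s|\geq|t|\}}\big)\,ds .
\]
It differs from $\int_{|s-t|<|t|/2}\lambda(s)\kappa(t-s)\,ds$ by at most
\[
E_2=C\int_\R\frac{|t|\,\lambda(s)}{t^2+s^2}\,ds=C\int_\R\frac{\lambda(|t|\sigma)}{1+\sigma^2}\,d\sigma .
\]
Replacing $\lambda(s)$ by $\lambda(t)$ in the truncated integral costs at most
\[
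E_3=\int_{-1/2}^{1/2}\big|\lambda(t+|t|\sigma)-\lambda(t)\big|\,|t|\,\kappa(t\sigma)\,d\sigma ,
\]
and by \eqref{slow} this integrand is at most $2K$. What remains is
\[
\lambda(t)\int_{|s|<|t|/2}\kappa(s)\,ds=2\lambda(t)\log|t|+O(t^{-2}).
\]
The errors $E_1,E_2,E_3$ are bounded. If $\lambda\to0$ at $\pm\infty$, they tend to zero by dominated convergence. For $E_3$, note that $|t|\kappa(t\sigma)\leq1/|\sigma|$.
\end{proof}

\end{document}
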